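\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\boxtimes$\medskip}

\begin{document}

\title{A Duffin--Schaeffer theorem for approximation\\ by rational subspaces}
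\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For $\psi:\N\to[0,1]$, consider the real numbers $x$ such that
$|x-p/q|<\psi(q)$ for infinitely many reduced fractions $p/q$. Gallagher
\cite{Ga1} showed that they form a set of zero or full measure. Koukoulopoulos
and Maynard \cite{KM}, confirming the conjecture of Duffin and Schaeffer, showed
that the measure is full exactly when $\sum_q\varphi(q)\psi(q)=\infty$. Neither
result requires $\psi$ to be monotonic. The theory is equally complete for
approximation by rational points, for approximation by rational hyperplanes, and
for systems of linear forms. There the zero-one laws are due to Beresnevich and
Velani \cite{BV1}, and the criteria for full measure can be found in
\cite{Ga2,PV,BV2,Ra}.

Points and hyperplanes are the two ends of a theory founded by Schmidt
\cite{Sc2} in 1967. In it a real subspace is approximated by rational subspaces
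of any given dimension, and the error is any one of the principal angles between
them. Much is known about the resulting exponents, see \cite{La,Jo,Gu}, and
Moshchevitin \cite{Mo} proved a metrical result for the first angle. For the
last angle, de Saxc\'e \cite{Sa} used diagonal flows to obtain Dirichlet's
theorem with the optimal exponent, and Pfitscher and Yu \cite{PY} have recently
proved a counting theorem. For arbitrary $\psi$, however, it was pointed out in
\cite[\S4]{BV1} that even a zero-one law is missing once the approximating
planes have intermediate dimension. To our knowledge none has appeared since.
In this paper we prove the zero-one law, together with the exact criterion for
full measure, for all dimensions and all angles.

Fix integers $1\le d,e\le n-1$ and put $m=n-e$. Let $\Gr(d,n)$ be the
Grassmannian of $d$-dimensional subspaces of $\R^n$, with its rotation invariant
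probability measure. We write $|\cdot|$ both for this measure and for Lebesgue
measure. The principal angles between $A\in\Gr(d,n)$ and $B\in\Gr(e,n)$ are the
numbers $\theta_j(A,B)\in[0,\pi/2]$ given by
\begin{equation}\label{angle}
\sin\theta_j(A,B)=\min_{A'\subset A,\ \dim A'=j}\ \ \max_{v\in A',\ \|v\|=1}\dist(v,B).
\end{equation}
They vanish identically for $j\le d+e-n$. So we fix $j$ with
$\max(0,d+e-n)<j\le\min(d,e)$ and put
$$
j'=n-d-e+j,\qquad c=jj'.
$$
Then $1\le j\le e$ and $1\le j'\le m$. The \emph{height} $H(B)$ of a rational
subspace is the largest absolute value of its Pl\"ucker coordinates, these being
normalised as coprime integers. Given $\psi:\N\to[0,1]$, let
$$
\cA(\psi)=\{A\in\Gr(d,n):\theta_j(A,B)<\psi(H(B))\text{ for infinitely many rational }B\in\Gr(e,n)\}.
$$
Finally, let $\varphi_k(h)=h^k\prod_{p\mid h}(1-p^{-k})$, so that
$\varphi_1=\varphi$ is Euler's function, and put
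$$
\Phi(h)=\frac{\varphi_e(h)\,\varphi_m(h)}{\varphi(h)}.
$$

\begin{theorem}\label{t1}
Let $n\ge3$. For all $d,e,j$ as above and every $\psi:\N\to[0,1]$,
$$
|\cA(\psi)|=\begin{cases}
0&\text{if }\ \sum_{h}\Phi(h)\psi(h)^c<\infty,\\[1ex]
1&\text{if }\ \sum_{h}\Phi(h)\psi(h)^c=\infty.
\end{cases}
$$
\end{theorem}

For $n=2$ we have $\Phi=\varphi$, and the same statement is the theorem of
\cite{KM}, which we do not use. For $n\ge3$ we have $\Phi(h)\asymp h^{n-1}$ if
$e\in\{1,n-1\}$, and $\Phi(h)\asymp h^n/\varphi(h)$ otherwise. The case $d=j=1$,
read in an affine chart, settles the problem raised in \cite{BV1}. Here the height
of a rational affine plane in $\R^N$ is that of the corresponding subspace of
$\R^{N+1}$.

\begin{corollary}
Let $1\le\ell\le N-2$ and $\psi:\N\to[0,1]$. The set of $x\in\R^N$ such that
$\dist(x,L)<\psi(H(L))$ for infinitely many rational affine planes $L$ of
dimension $\ell$ has zero or full measure according as
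$$
\sum_{h=1}^\infty\frac{h^{N+1}}{\varphi(h)}\,\psi(h)^{N-\ell}
$$
converges or diverges.
\end{corollary}

If $\psi$ is monotonic, the series in Theorem~\ref{t1} can be replaced by
$\sum h^{n-1}\psi(h)^c$ and the norm defining the height is immaterial. We thus
obtain Khintchine's theorem for every angle, also for Schmidt's Euclidean
height. For general $\psi$ and $2\le e\le n-2$ this simpler series gives the
wrong answer, and it is the \emph{convergence} half that fails. Indeed, take
$h_1<h_2<\cdots$ with $h_k/\varphi(h_k)\ge k^2$, let
$h_k^{n-1}\psi(h_k)^c=k^{-2}$, and let $\psi$ vanish elsewhere.

The proof averages over a group of affine maps on matrices, whose integer points
preserve denominators. The model is Schmidt's second moment argument
\cite{Sc1}, based on the formulae of Siegel \cite{Si} and Rogers \cite{Ro}; see
\cite{Ki} for related formulae for sublattices. The difficulty is that the
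second moment is infinite as soon as $e,m\ge2$, because two rational subspaces
may intersect. We discard the subspaces responsible for this. For $e\ne m$ we
control both the loss and the remaining pairs by an endpoint inequality for a
Radon transform, and the argument works for arbitrary measurable targets
(Theorem~\ref{t2}). The case $e=m$, which includes lines in $\R^3$, is critical
and needs a separate argument. Hausdorff measures and conditions on several
angles are treated in \S4.

\section{Auxiliary results}

From now on $n\ge3$. Let $M$ be the space of real $m\times e$ matrices, and let
$M(\Z)$, $M(\Q)$ and $M(\Q/\Z)$ have the obvious meaning. The letters $r$ and
$s$ always denote non-negative integers with $r+s=e$.

A class $\xi\in M(\Q/\Z)$ is a homomorphism $\Z^e\to(\Q/\Z)^m$. Its
\emph{denominator} $\den\xi$ is the order of its image, and $\xi$ is
\emph{cyclic} if the image is cyclic. For a rational subspace $C\subset\R^e$ we
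write $\xi|_C$ for the restriction of $\xi$ to $C\cap\Z^e$. The same terms apply
to $Z\in M(\Q)$ through its class. The Smith normal form shows that
$\den Z^{\mathsf T}=\den Z$.

For $x\in M$ let $B_x=\{(v,xv):v\in\R^e\}$. If $Z\in M(\Q)$, then
$B_Z\cap\Z^n$ projects onto a sublattice of index $\den Z$ in $\Z^e$. Up to
sign, the coprime Pl\"ucker coordinates of $B_Z$ are therefore $\den Z$ and the
products of $\den Z$ with the minors of $Z$. In particular these products are
integers, and
\begin{equation}\label{height}
H(B_Z)=\den Z\iff\text{all minors of $Z$ lie in $[-1,1]$}.
\end{equation}

Let $J_k(h)$ be the number of homomorphisms $\Z^k\to(\Q/\Z)^m$ whose image has
order $h$.

\begin{lemma}\label{l1}
{\rm(i)} There are $\Phi(h)$ cyclic classes of denominator $h$. Moreover
$J_k(h)\ll h^{m+k}/\varphi(h)$ for $k\ge1$, and
$J_e(h)\asymp\Phi(h)\gg h^{n-1}$.

{\rm(ii)} Let $C$ be a rational subspace of dimension $s<e$. A homomorphism
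$C\cap\Z^e\to(\Q/\Z)^m$ with image of order $g$ has exactly $g^rJ_r(h/g)$
extensions of denominator $h$ if $g\mid h$, and none otherwise.
\end{lemma}

\pf There are $\varphi_m(h)/\varphi(h)$ cyclic subgroups of order $h$ in
$(\Q/\Z)^m$, and $\varphi_e(h)$ surjections from $\Z^e$ onto each. By the Hermite
normal form, the number of sublattices of index $h$ in $\Z^k$ is
$$
\sum_{h_1\cdots h_k=h}h_2h_3^2\cdots h_k^{k-1}\ll h^{k-1}\sum_{g\mid h}g^{-1}\le h^k/\varphi(h),
$$
and each is the kernel of at most $h^m$ homomorphisms. This bounds $J_k$ and
gives $J_e\asymp\Phi$ if $e,m\ge2$. If $\min(e,m)=1$, every class is cyclic.

For (ii), write $\Z^e=(C\cap\Z^e)\oplus\Z^r$. The quotient of $(\Q/\Z)^m$ by the
given image is isomorphic to $(\Q/\Z)^m$. An extension has denominator $h$
exactly when the induced map from $\Z^r$ to this quotient has image of order
$h/g$, and each such map has $g^r$ lifts.
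\eop

We use $\omega$ for any function of the form
$\omega(h)=\prod_{p\mid h}(1+Kp^{-\delta})$, where the constants $K,\delta>0$
may change from one occurrence to the next. Such a function is
submultiplicative, and $\omega(g)\le\omega(h)$ if $g\mid h$. Fixed powers of
$\omega(h)$, the ratio $h/\varphi(h)$ and the sums
$\sum_{g\mid h}g^{-\delta}\omega(g)$ are all bounded by functions of the same
form. Expanding the product gives $\sum_{h\le X}\omega(h)\ll X$. For a finite
set $S\subset\N$ put
$$
w(S)=\sum_{h\in S}h^{n-1}.
$$

\begin{lemma}\label{l2}
Let $0<\alpha,\alpha'<n$ and $0\le\beta<\alpha'/n$. Uniformly in finite sets
$S,S'\subset\N$,
\begin{align}
\sum_{h\in S}h^{n-1-\alpha}\omega(h)&\ll w(S)^{1-\alpha/n},\label{sum1}\\
\sum_{h\in S,\,h'\in S'}h^{n-1-\alpha}h'^{\,n-1-\alpha'}\omega(h)\omega(h')\gcd(h,h')^\beta
&\ll w(S)^{1-\alpha/n}w(S')^{1-\alpha'/n}.\label{sum2}
\end{align}
\end{lemma}

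\pf Put $X=w(S)^{1/n}$. The terms of (\ref{sum1}) with $h\le X$ contribute
$O(X^{n-\alpha})$. By H\"older's inequality with an exponent $k>n/\alpha$, the
others contribute at most
$$
w(S)^{1-1/k}\Big(\sum_{h>X}h^{n-1-k\alpha}\omega(h)^k\Big)^{1/k}\ll X^{n-\alpha}.
$$
This proves (\ref{sum1}). Applying it to the set $\{h'/g:h'\in S',\ g\mid h'\}$
gives
$$
\sum_{h'\in S',\ g\mid h'}h'^{\,n-1-\alpha'}\omega(h')\ll g^{-\alpha'/n}\omega(g)\,w(S')^{1-\alpha'/n}.
$$
Now bound $\gcd(h,h')^\beta$ by the sum of $g^\beta$ over the common divisors $g$
of $h$ and $h'$. Since $\sum_{g\mid h}g^{\beta-\alpha'/n}\omega(g)\le\omega(h)$,
another application of (\ref{sum1}) gives (\ref{sum2}).
\eop

Next consider the affine maps
$$
q:Z\mapsto aZb^{-1}+y,\qquad a\in\SL_m(\R),\quad b\in\SL_e(\R),\quad y\in M.
$$
We choose $a$ and $b$ at random in fundamental domains for
$\SL_m(\R)/\SL_m(\Z)$ and $\SL_e(\R)/\SL_e(\Z)$, and then $y$ in one for
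$M/aM(\Z)b^{-1}$, each time using the Haar measure of total mass one.
Expectation is denoted by $\E$, with subscripts when only some of the variables
are averaged. For a rational subspace $C\subset\R^e$, let $\|bC\|$ be the covolume
of $b(C\cap\Z^e)$ in $bC$; this is $1$ if $C=0$. For $u\in\Gr(s,e)$ and a Borel
function $F\ge0$ on $M$, let
$$
R_uF(x)=\int_{\{W\in M\,:\,W|_u=0\}}F(x+W)\,dW
$$
with the Euclidean measure. This depends on $x$ only through $x|_u$.

\begin{lemma}\label{l3}
{\rm(i)} Let $1\le s<e$. There is a constant $K>0$ such that for all Borel $F\ge0$,
$$
\E_b\sum_{\dim C=s}F(bC,\|bC\|)=K\int_{\Gr(s,e)}\int_0^\infty F(u,X)X^{e-1}\,dX\,du.
$$

{\rm(ii)} Let $F_\xi,F'_\xi\ge0$ be Borel functions on $M$, indexed by
$\xi\in M(\Q/\Z)$ and depending only on the orbit $\SL_m(\Z)\xi$. For each $b$
we have $\E_y\sum_{Z\in M(\Q)}F_Z(qZ)=\sum_\xi\int F_\xi$. If $C$ is a rational
subspace of codimension $r$ with $1\le r<m$, then
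$$
\E_{a,y}\sum_{\substack{Z,Z'\in M(\Q)\\ \ker(Z'-Z)=C}}F_Z(qZ)F'_{Z'}(qZ')
=\|bC\|^{-m}\sum_{\xi|_C=\xi'|_C}\int_MF_\xi\,R_{bC}F'_{\xi'}\,dx.
$$
\end{lemma}

\pf Part (i) is the mean value formula for primitive sublattices, see
\cite{Th,Ki}. The first formula in (ii) follows by unfolding.

For the second, let $O$ be an $\SL_m(\Z)$-orbit of $m\times r$ matrices over
$\Q/\Z$. Consider the functional $f\mapsto\E_a\sum f(aU)$, where $U$ runs over
the rational $m\times r$ matrices of rank $r$ with class in $O$. It is an
$\SL_m(\R)$-invariant measure on the real matrices of rank $r$. These form a
single orbit because $r<m$, so the measure is $K_O$ times Lebesgue measure.
Taking $f$ to be the indicator of a large ball and using Fatou's lemma gives
$K_O\ge\#O$. The formula of Siegel and Rogers \cite{Si,Ro} for $r$ independent
lattice vectors says that $K_{\{0\}}=1$. After scaling, it says that the sum of
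$K_O$ over the orbits killed by an integer $k$ is $k^{mr}$. Hence $K_O=\#O$ for
every $O$.

Now let the rows of the $r\times e$ matrix $\pi$ be a basis of
$C^\perp\cap\Z^e$, and write $Z'-Z=U\pi$. The average over $y$ equals
$$
\sum_U\sum_\xi\int_MF_\xi(x)F'_{\xi+U\pi}(x+aU\pi b^{-1})\,dx.
$$
By what we have just shown, averaging over $a$ replaces the sum over $U$ by a
sum over its class and an independent Lebesgue integral over $aU$. The classes
$U\pi$ run once through those that vanish on $C\cap\Z^e$. The rows of
$\pi b^{-1}$ span a lattice of covolume $\|bC\|$, so the map $U\mapsto U\pi b^{-1}$
has Jacobian $\|bC\|^m$. The formula follows.
\eop

The next inequality is the dual of an estimate stated by Drury for Radon
transforms between affine Grassmannians; see \cite[\S2.2]{Ru}. We include a short
deduction from the $k$-plane theorem of Christ \cite{Ch}. That theorem says that
integration over affine $r$-planes in $\R^e$, where $1\le r<e$, is bounded from
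$L^{(e+1)/(r+1)}$ to $L^{e+1}$.

\begin{lemma}\label{l4}
Let $1\le s<e$. For every Borel function $F\ge0$ on $M$,
$$
\int_{\Gr(s,e)}\int_MF\,(R_uF)^{e/m}\,dx\,du\ll\|F\|_{n/(n-s)}^{n/m}.
$$
\end{lemma}

\pf The left side is the integral of $(R_uF)^{n/m}$ over the pairs $(u,x|_u)$.
Put $\lambda_m=e/(e+m)$. By duality, writing the test function as
$G^{\lambda_m}$ with $G\ge0$, the lemma is equivalent to
\begin{equation}\label{dual}
\Big\|\,\|G(u,x|_u)\|_{L^{\lambda_m}(du)}\Big\|_{L^{e/s}(dx)}\ll\|G\|_1.
\end{equation}
We use induction on $m$ with $e$ fixed. The case $m=1$ is Christ's theorem. For
$m\ge2$ write $x=(x',z)$, where $z$ is the last row. Let $G'(u,x'|_u)$ be the
integral of $G$ over $z|_u$, and write $G=G'G''$, where the integral of $G''$
over $z|_u$ is at most $1$. With $\lambda=\lambda_{m-1}$, H\"older's inequality
gives
$$
\|G\|_{L^{\lambda_m}(du)}\le\|G'^\lambda G''\|_{L^{\lambda_1}(du)}\Big(\int G'^\lambda du\Big)^{(m-1)/e}.
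$$
Fix $x'$. The second factor does not depend on $z$. By the case $m=1$, the
$L^{e/s}(dz)$ norm of the first is $O(\int G'^\lambda du)$. The $L^{e/s}(dz)$
norm of the left side is therefore $O(\|G'\|_{L^\lambda(du)})$. Taking the norm in
$x'$ and using the induction hypothesis gives (\ref{dual}).
\eop

A \emph{transversal} of a $k\times k$ matrix is a set of $k$ entries, one from
each row and each column.

\begin{lemma}\label{l5}
Let the entries of a transversal of a $k\times k$ matrix be independent random
variables, and let the other entries be fixed. If the former are uniform on real
intervals of lengths $\ell_1,\dots,\ell_k$, the mean of $|\det|^{-1/2}$ is
$O_k((\ell_1\cdots\ell_k)^{-1/2})$. If they are uniform on $\Z_p$, the mean of
$|\det|_p^{-1/2}$ is at most $(1+p^{-1/2})^k$.
\end{lemma}

\pf The determinant is an affine function of one entry $z$ of the transversal,
with the complementary minor as slope up to sign. Uniformly in $z_0$, the mean of
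$|z-z_0|^{-1/2}$ is $O(\ell^{-1/2})$ on an interval of length $\ell$, and at most
$1+p^{-1/2}$ on $\Z_p$. Now apply induction to the minor.
\eop

\section{Proof of Theorem \ref{t1}}

We begin with the convergence case. After a permutation of coordinates, a
subspace of height $h$ is $B_Z$ with $\den Z=h$ and all entries of $Z$ in
$[-1,1]$. So there are $O(\Phi(h))$ such subspaces. By (\ref{angle}),
$\theta_j(A,B)$ is comparable to the distance from $A$ to
$$
\Sigma_B=\{A\in\Gr(d,n):\dim A\cap B\ge j\}.
$$
Put $D=d(n-d)$. The set $\Sigma_B$ is a smooth image of the compact manifold of
pairs $(A',A)$ with $A'\subset A\cap B$ and $\dim A'=j$. This manifold has
dimension $j(e-j)+(d-j)(n-d)=D-c$. Consequently, uniformly in $B$,
\begin{equation}\label{cover}
\{A:\theta_j(A,B)<\ve\}\ \text{ is covered by $O(\ve^{c-D})$ balls of radius $\ve$.}
\end{equation}
This set therefore has measure $O(\ve^c)$, and the Borel--Cantelli lemma applies.

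For the divergence case we let the rational subspaces move while $A$ stays fixed.
Let $\cQ$ be the group of maps $tq:Z\mapsto t(aZb^{-1}+y)$ with $t>0$ and $q$ as
above. It acts on $\R^n=\R^e\times\R^m$ by $(v,v')\mapsto(bv,t(av'+ybv))$, and
$tq$ takes $B_Z$ to $B_{tqZ}$.

\begin{lemma}\label{l6}
For almost every $A_0\in\Gr(d,n)$, after a permutation of coordinates, the orbit
$\cQ A_0$ is open and the following holds. There are a neighbourhood $\cU$ of the
identity in $\cQ$ and compact sets $V(\ve)\subset M$, increasing with
$\ve\in(0,1]$, such that $|V(\ve)|\asymp\ve^c$ and
$$
H(B_Z)=\den Z,\qquad\theta_j\big((tq)^{-1}A_0,B_Z\big)<\ve
$$
whenever $tq\in\cU$, $Z\in M(\Q)$ and $tqZ\in V(\ve)$.
\end{lemma}

\pf Apply a random rotation to a pair of subspaces whose intersection has
dimension $j$. This shows that for almost every $A_0$ there is $B_0\in\Gr(e,n)$
with $\dim A_0\cap B_0=j$ such that one Pl\"ucker coordinate of $B_0$ is strictly
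larger in absolute value than the others. After a permutation, $B_0=B_{x_0}$ and
all minors of $x_0$ lie in $(-1,1)$. We may also assume that $A_0$ is transversal
to all coordinate subspaces. Up to scalars, $\cQ$ is the identity component of the
stabiliser of $\{0\}\times\R^m$, so $\cQ A_0$ is open.

Write $A_0=(A_0\cap B_0)\oplus A''$ and choose a complement $B_1\supset A''$ of
$B_0$. Take a basis of $B_0$ whose first $j$ vectors span $A_0\cap B_0$, and a
basis of $B_1$ whose last $m-j'$ vectors span $A''$. A matrix $W\in M$ then
defines a map $B_0\to B_1$. If $W$ is small, the graph of this map is
$B_{\Theta(W)}$, where
$$
\Theta(W)=(L_1W+L_2)(L_3W+L_4)^{-1},\qquad\Theta(0)=x_0,
$$
and $L_1,\dots,L_4$ are the blocks of a fixed invertible matrix. The map $\Theta$
is a diffeomorphism near $0$.

Fix a small $\delta>0$. Let $\Pi(\ve)$ be the box of matrices whose entries are at
most $\delta\ve$ in absolute value in the upper left $j'\times j$ block, and at
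most $\delta$ elsewhere. Put $V(\ve)=\Theta(\Pi(\ve))$, so that
$|V(\ve)|\asymp\ve^c$. If $W\in\Pi(\ve)$, the part of its graph above $A_0\cap B_0$ has
dimension $j$ and lies within an angle $O(\delta\ve)$ of $A_0$. Thus
$\theta_j(A_0,B_x)\ll\delta\ve$ for $x\in V(\ve)$. By (\ref{angle}), a linear map
near the identity changes each angle by a bounded factor. The lemma now follows
from (\ref{height}) if $\delta$ and $\cU$ are small enough.
\eop

Fix such an $A_0$. Constants in estimates involving $V(\ve)$ may depend on it.
Suppose that $\sum\Phi(h)\psi(h)^c=\infty$. Rounding down, we may assume that the
non-zero values of $\psi$ are powers of $1/2$. Put $V(0)=\emptyset$. It is enough
to prove that
\begin{equation}\label{goal}
\#\{Z\in M(\Q):tqZ\in V(\psi(\den Z))\}=\infty\quad\text{for almost all $tq$ near the identity.}
\end{equation}
Indeed, $tq\mapsto(tq)^{-1}A_0$ is a submersion. So (\ref{goal}) and
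Lemma~\ref{l6} show that $\cA(\psi)$ has full measure in a neighbourhood of
$A_0$, and such neighbourhoods cover almost all of $\Gr(d,n)$.

When $e\ne m$ the shape of the targets plays no part.

\begin{theorem}\label{t2}
Let $e\ne m$. Let $T_1,T_2,\dots$ be Borel subsets of $M$, and put
$$
\mu=\sum_hJ_e(h)|T_h|,\qquad N(q)=\#\{Z\in M(\Q):qZ\in T_{\den Z}\}.
$$
If $1\le\mu<\infty$, then
$$
\E\,|N-\mu|\ll\mu^{1-1/(2\max(e,m))},
$$
with a constant depending only on $n$. If $\mu=\infty$, then $N(q)=\infty$ for
almost every $q$.
\end{theorem}

Applied for each $t$ to $T_h=t^{-1}V(\psi(h))$, this gives (\ref{goal}) for
$e\ne m$. We prove Theorem~\ref{t2} in \S3.1, and (\ref{goal}) for $e=m$ in \S3.2.

\subsection{Proof of Theorem \ref{t2}}

The second assertion follows from the first on passing to subsets of the $T_h$
for which $\mu$ is finite and large. By transposition we may assume that $e<m$.
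Put $\gamma=e/m<1$. For $1\le s<e$ and $g\in\N$ define
$$
F_{s,g}=g^r\sum_{k\ge1}J_r(k)\one_{T_{gk}},\qquad
I_s=\sum_gJ_s(g)\int_{\Gr(s,e)}\int_MF_{s,g}\,(R_uF_{s,g})^\gamma\,dx\,du.
$$
By Lemma~\ref{l1}(ii), $F_{s,g}$ is the sum of $\one_{T_{\den\xi}}$ over the
classes $\xi$ having a prescribed restriction, of denominator $g$, to a given
rational subspace of dimension $s$.

\bigskip
\noindent\textbf{The main estimate.} We claim that
\begin{equation}\label{Is}
I_s\ll\mu^{(n-s)/m}.
\end{equation}
For $x\in M$ let $S(x)=\{h:x\in T_h\}$ and $w(x)=w(S(x))$. By Lemma~\ref{l1}(i) we
have $\int w\,dx\ll\mu$. In particular $S(x)$ is finite almost everywhere. Since
$J_r(k)\ll k^{n-1-s}\omega(k)$, the bound (\ref{sum1}) gives
$$
F_{s,g}\ll g^r(g^{1-n}w)^{1-s/n}=g^{1-m-s/n}\,w^{1-s/n}.
$$
Use this for the factor $F_{s,g}^\gamma$ of $F_{s,g}^{1+\gamma}$, and the
definition for the remaining factor. As $J_s(g)\ll g^{m+s-1}\omega(g)$, we obtain
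$$
\sum_gJ_s(g)F_{s,g}^{1+\gamma}\ll w^{\gamma(1-s/n)}\sum_{h\in S(x)}h^{n-1-s}\omega(h)\sum_{g\mid h}g^{-r+\gamma(1-s/n)}.
$$
The exponent of $g$ is negative, so the inner sum can be absorbed in $\omega(h)$.
By (\ref{sum1}) again,
$$
\Big(\sum_gJ_s(g)F_{s,g}^{1+\gamma}\Big)^{1/(1+\gamma)}\ll w^{1-s/n}.
$$
Now $1+\gamma=n/m\ge n/(n-s)$. Lemma~\ref{l4} and Minkowski's integral inequality
therefore give
$$
I_s\ll\sum_gJ_s(g)\|F_{s,g}\|_{n/(n-s)}^{1+\gamma}\ll\|w^{1-s/n}\|_{n/(n-s)}^{1+\gamma}\ll\mu^{(n-s)/m},
$$
which is (\ref{Is}).

\bigskip
\noindent\textbf{The discarded matrices.} Call a matrix $Z$ counted by $N(q)$
\emph{bad} if there is a rational subspace $C$, of some dimension $1\le s<e$, such that
$$
\|bC\|^{-m}R_{bC}F_{s,g}(qZ)>\mu,\qquad\text{where }g=\den(Z|_C).
$$
Otherwise call $Z$ \emph{good}. Let $N_0$ and $N_1$ count the good and the bad
matrices. For fixed $b$, the condition depends only on the point $qZ$ and on the
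$\SL_m(\Z)$-orbit of the class of $Z$, so Lemma~\ref{l3} applies. It gives $\E N=\mu$ and
\begin{align}
\E N_1&\ll\sum_s\sum_gJ_s(g)\iint F_{s,g}(x)\int_{X^m<R_uF_{s,g}(x)/\mu}X^{e-1}\,dX\,dx\,du\notag\\
&\ll\mu^{-\gamma}\sum_sI_s\ll\mu^{1-1/m}.\label{bad1}
\end{align}

\bigskip
\noindent\textbf{The second moment.} We sort the pairs $(Z,Z')$ counted by
$N_0^2$ according to $C=\ker(Z'-Z)$. The pairs with $Z=Z'$ contribute at most
$\mu$ to $\E N_0^2$. Those with $C=0$ contribute at most $\mu^2$, by
Lemma~\ref{l3}(ii) with $r=e<m$. When $\dim C=s$ with $1\le s<e$, we keep only the
information that $C$ does not make $Z$ bad. By Lemma~\ref{l3} these pairs
contribute
$$
\ll\sum_gJ_s(g)\iint F_{s,g}\,R_uF_{s,g}\int_{X^m\ge R_uF_{s,g}/\mu}X^{e-m-1}\,dX\,dx\,du
\ll\mu^{1-\gamma}I_s\ll\mu^{2-s/m}.
$$
The integral over $X$ converges because $e<m$. Hence
$\E N_0^2\le\mu^2+O(\mu^{2-1/m})$, and by (\ref{bad1})
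$$
\E(N_0-\mu)^2=\E N_0^2-\mu^2+2\mu\,\E N_1\ll\mu^{2-1/m}.
$$
Since $|N-\mu|\le|N_0-\mu|+N_1$, the theorem follows.
\eop

\subsection{The case $e=m$}

Now $n=2e$ and $e\ge2$. Two steps of the above argument fail. The integral over
$X$ diverges logarithmically, and the maps $q$ preserve $\det(Z'-Z)$. We deal
with the first by truncating for $Z^{\mathsf T}$ as well as for $Z$. We deal with
the second by averaging over $t$; dilations play a similar part in the planar case
of \cite{Sc1}. We also need two properties of the sets $V(\ve)$ constructed in
Lemma~\ref{l6}. Put
$$
\Gamma_s(\ve,\ve')=\int_{\Gr(s,e)}\int_{V(\ve')}R_u\one_{V(\ve)}(x)\,dx\,du,
$$
which is symmetric in $\ve$ and $\ve'$.

\begin{lemma}\label{l7}
Let $0<\ve'\le\ve\le1$. Then
\begin{equation}\label{det}
\int_{V(\ve')}\int_{V(\ve)}|\det(x-x')|^{-1/2}\,dx\,dx'\ll\ve'^c\,\ve^{c(1-1/n)}.
\end{equation}
Moreover there are $a_\ve,b_\ve\in\SL_e(\R)$ and $\rho_\ve>0$ such that
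$a_\ve V(\ve)b_\ve^{-1}$ has diameter $O(\rho_\ve)$ and, for $1\le s<e$ and every
sufficiently small fixed $\kappa>0$,
\begin{equation}\label{sect}
\rho_\ve^{\kappa r}\,\Gamma_s(\ve,\ve')\ll\ve'^c\,\ve^{c(r/e+\kappa r/e^2)}.
\end{equation}
\end{lemma}

\pf The matrix $P(W')=L_1-\Theta(W')L_3$ is a Schur complement in an invertible
matrix and so is invertible. A direct computation gives
\begin{equation}\label{mob}
\Theta(W)-\Theta(W')=P(W')(W-W')(L_3W+L_4)^{-1}.
\end{equation}
It is therefore enough to prove (\ref{det}) with $\Pi$ in place of $V$. A random
transversal meets the $j'\times j$ block in $c/e$ entries on average, so some
transversal meets it in at most $c/e$ entries. Lemma~\ref{l5} applied to this
transversal gives (\ref{det}).

We may also replace $V$ by $\Pi$ in $\Gamma_s$. To see this, consider the compact
manifold of triples of subspaces $(C_0,B,B')$ of $\R^n$, of dimensions $s,e,e$, with
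$C_0\subset B\cap B'$. The quantity $\Gamma_s$ is the measure of the set of triples
with $B=B_x$, $B'=B_{x'}$, $x\in V(\ve)$ and $x'\in V(\ve')$, computed in the
coordinates $(u,x|_u,x|_{u^\perp},x'|_{u^\perp})$. The splitting $B_0\oplus B_1$
gives a second such system of coordinates. The two measures have smooth positive
densities, so they are comparable on the compact set where $x,x'\in V(1)$.

Let $\mathcal E\subset\R^e$ be the ellipsoid with semi-axes $\ve$ in the first $j$
coordinate directions and $1$ in the others. Let $\lambda(u)$ be the
$r$-dimensional volume of $\mathcal E\cap u^\perp$. Treating the rows separately, we
see that $R_u\one_{\Pi(\ve)}\ll\lambda(u)^{j'}$ on $\Pi(\ve)$. Hence
$$
\Gamma_s(\ve,\ve')\ll\ve'^c\,\|\lambda\|_{j'}^{j'}.
$$
The formula of Furstenberg and Tzkoni \cite{FT} states that $\int\lambda^e\,du$ is a
constant multiple of $|\mathcal E|^r$. Thus
$\|\lambda\|_{j'}\le\|\lambda\|_e\asymp\ve^{jr/e}$, and
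$\Gamma_s(\ve,\ve')\ll\ve'^c\ve^{cr/e}$.

Suppose that $j'=e$. By (\ref{mob}) with $W=0$, the first $j$ columns of
$(x-x_0)L_4$ are $O(\ve)$ for $x\in V(\ve)$. A unimodular rescaling of the columns
makes all of them $O(\ve^{j/e})$. So we can take $\rho_\ve=\ve^{c/e^2}$, and
(\ref{sect}) follows. If $j=e$, the same argument applies to the first $j'$ rows of
$P(0)^{-1}(x-x_0)$.

Finally suppose that $j,j'<e$. Take $a_\ve=b_\ve=I$ and $\rho_\ve=1$. Put
$\ell=\min(j,r)$, so that $\ell>jr/e$. Let $\Delta(u)$ be the product of the $\ell$
largest singular values of the projection of $u^\perp$ to the first $j$
coordinates. Then $\lambda(u)\ll\ve^\ell/\Delta(u)$. The function $\Delta^2$ is real
analytic and not identically zero, so $\Delta^{-\tau}$ is integrable for some
$0<\tau<1$. Hence $\|\lambda\|_\tau\ll\ve^\ell$. As $\tau<j'<e$, H\"older's
inequality gives $\|\lambda\|_{j'}\ll\ve^{jr/e+\kappa_0}$ for some $\kappa_0>0$. This
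proves (\ref{sect}) for small $\kappa$.
\eop

Fix such a $\kappa$ with $\kappa\le1/(10n)$. Fix a smooth function $\chi\ge0$,
compactly supported in $(0,\infty)$, with $\chi(1)>0$ and
$\int\chi(\tau)\,d\tau/\tau=1$. From now on $\E$ includes an average over $t$, with
$\tau=t^e$ distributed according to $\chi(\tau)\,d\tau/\tau$. Let $S$ be a finite
subset of the support of $\psi$ such that
$$
\mu:=\sum_{h\in S}\Phi(h)\,|V(\psi(h))|\ge1.
$$
Let $N$ be $t^{e^2}$ times the number of cyclic $Z\in M(\Q)$ with $\den Z\in S$ and
$tqZ\in V(\psi(\den Z))$. Then $\E N=\mu$.

For $h,h'\in S$ write $\ve=\psi(h)$ and $\ve'=\psi(h')$. The off-diagonal error terms
will be bounded by sums of the form
$$
\mathfrak S(\alpha,\alpha',\beta)=\sum_{\substack{h,h'\in S\\ \ve'\le\ve}}
h^{n-1-\alpha}h'^{\,n-1-\alpha'}\omega(h)\omega(h')\gcd(h,h')^\beta\,
\ve'^c\,\ve^{c(1-(\alpha+\alpha')/n)}.
$$
If $\alpha,\alpha'>0$, $1\le\alpha+\alpha'\le n$ and $0\le\beta<\alpha'/n$, then
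\begin{equation}\label{frakS}
\mathfrak S(\alpha,\alpha',\beta)\ll\mu^{2-1/n}.
\end{equation}
Indeed, put $\mu_\ve=\ve^c\,w(\{h\in S:\psi(h)=\ve\})$, so that $\sum_\ve\mu_\ve\ll\mu$.
Since $\ve$ and $\ve'$ are powers of $1/2$, the bound (\ref{sum2}) gives
$$
\mathfrak S\ll\sum_{\ve'\le\ve}\mu_\ve^{1-\alpha/n}\mu_{\ve'}^{1-\alpha'/n}(\ve'/\ve)^{c\alpha'/n}
\ll\sum_\ve\mu_\ve^{2-(\alpha+\alpha')/n}\ll\mu^{2-(\alpha+\alpha')/n}.
$$

\bigskip
\noindent\textbf{Pairs with invertible difference.} We show that these contribute
$\mu^2+O(\mu^{2-1/n})$ to $\E N^2$. Fix $h,h'\in S$. For $W\in M(\Q)$ let $\nu(W)$ be
the number of cyclic classes $\xi$ of denominator $h$ for which $\xi+W$ is cyclic
of denominator $h'$. Put $f(x)=|V(\ve)\cap(V(\ve')-x)|$. After averaging over $y$, the
contribution of $(h,h')$ is
$$
\E_{t,a,b}\ t^{e^2}\sum_{W\in\GL_e(\Q)}\nu(W)f(taWb^{-1}).
$$
Unfold the integral over $a$ and substitute $x=taWb^{-1}$. By the formula for the
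volume of $\SL_e(\R)/\SL_e(\Z)$ \cite{Si}, we have
$dx=\zeta(2)\cdots\zeta(e)\,|\det x|^e\,da\,d\tau/\tau$. The contribution therefore
equals $\int_Mf(x)\,\mathcal K(|\det x|)\,dx$, where
$$
\mathcal K(Y)=\frac1{\zeta(2)\cdots\zeta(e)}\sum_{W\in\GL_e(\Z)\backslash\GL_e(\Q)}
\frac{\nu(W)}{|\det W|^e}\ \chi\Big(\frac Y{|\det W|}\Big).
$$
We claim that for all $Y>0$,
\begin{equation}\label{kernel}
\mathcal K(Y)=\Phi(h)\Phi(h')\Big(1+O\big((hh'Y)^{-1/2}\omega(h)\omega(h')\big)\Big).
\end{equation}
Granted this, the main terms add up to $\mu^2$. By (\ref{det}) and symmetry, the
errors add up to $O(\mathfrak S(\frac12,\frac12,0))$, and (\ref{frakS}) applies.

To prove (\ref{kernel}), consider the series
$\mathcal D(z)=\sum_W\nu(W)|\det W|^{-e-z}$ over the same cosets, for
$\operatorname{Re}z>0$. A coset is determined by its localisations, and $\nu$ is a
product of local factors. So $\mathcal D$ is an Euler product. The coset
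$\GL_e(\Z_p)W$ has additive measure $|\det W|_p^e\prod_{i=1}^e(1-p^{-i})$, and for
$p\nmid hh'$ the Euler factor is $\prod_{i=1}^e(1-p^{-z-i})^{-1}$. It follows that
$$
\mathcal D(z)=\Phi(h)\Phi(h')\,\zeta(z+1)\cdots\zeta(z+e)\,\mathcal P(z),\qquad
\mathcal P(z)=\prod_{p\mid hh'}\Big(\mathcal M_p(z)\prod_{i=1}^e\frac{1-p^{-z-i}}{1-p^{-i}}\Big).
$$
Here $\mathcal M_p(z)$ is the mean of $|\det(Z-Z')|_p^z$, where $Z$ and $Z'$ are
independent and uniform among the matrices over $\Q_p$ whose classes modulo
$\Z_p$ are cyclic, with denominators the $p$-parts of $h$ and $h'$.

The difference $Z-Z'$ is distributed as
$U+h^{-1}v_1v_2^{\mathsf T}-h'^{-1}v_3v_4^{\mathsf T}$. Here $U$ is a uniform matrix
over $\Z_p$, the $v_i$ are uniform primitive vectors in $\Z_p^e$, and all five are
independent. In this representation
$$
-hh'\det(Z-Z')=\det\begin{pmatrix}U&v_1&v_3\\ v_2^{\mathsf T}&-h&0\\ v_4^{\mathsf T}&0&h'\end{pmatrix}.
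$$
Because $e\ge2$, this matrix has a transversal that avoids the lower right
$2\times2$ block. We drop the condition of primitivity and apply Lemma~\ref{l5} to get
$$
\mathcal M_p(-\tfrac12)\le|hh'|_p^{1/2}\,(1-p^{-e})^{-4}(1+p^{-1/2})^{e+2}.
$$
Hence $\mathcal P$ is continuous and bounded on the strip
$-\frac12\le\operatorname{Re}z\le1$ and holomorphic inside it. Moreover
$\mathcal P(0)=1$, and $\mathcal P(z)\ll(hh')^{-1/2}\omega(h)\omega(h')$ on the left
edge. Let $\widehat\chi(z)=\int\chi(\tau)\tau^{-z}\,d\tau/\tau$, which decays rapidly
in vertical strips. By Mellin inversion,
$$
\mathcal K(Y)=\frac1{\zeta(2)\cdots\zeta(e)}\cdot\frac1{2\pi i}\int_{\operatorname{Re}z=1}\widehat\chi(z)\,Y^z\,\mathcal D(z)\,dz.
$$
Move the line to $\operatorname{Re}z=-\frac12$. The pole at $z=0$ gives the main term
of (\ref{kernel}), and the new integral gives the error term.

\bigskip
\noindent\textbf{The discarded matrices.} Fix $0<\eta<1$. Let $Z$ be counted by $N$,
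with $h=\den Z$ and $\ve=\psi(h)$. Call $Z$ \emph{bad} if there is a rational
subspace $C$, of some dimension $1\le s<e$, such that
$$
\|b_\ve bC\|^e<\eta\,h^s\den(Z|_C)^{-2e}\qquad\text{or}\qquad
\|(a_\ve a)^{-\mathsf T}C\|^e<\eta\,h^s\den(Z^{\mathsf T}|_C)^{-2e}.
$$
Write $N=N_0+N_1$, where $N_1$ is the part coming from bad matrices. By
Lemma~\ref{l1}, the number of classes with $\den\xi=h$ and $\den(\xi|_C)=g$ is
$$
J_s(g)\,g^rJ_r(h/g)\ll h^{n-1-s}g^s\,\frac g{\varphi(g)}\,\frac h{\varphi(h)}\ll\Phi(h)\,h^{-s}g^{s+1}.
$$
By Lemma~\ref{l3}(i) and the invariance of Haar measure, the expected number of $C$
with $\|b_\ve bC\|^e<Y$ is $O(Y)$. The second condition is treated in the same way.
Therefore
\begin{equation}\label{bad2}
\E N_1\ll\eta\mu\sum_{s<e}\sum_gg^{s+1-2e}\ll\eta\mu.
\end{equation}

\bigskip
\noindent\textbf{Pairs with singular difference.} Let $Z$ and $Z'$ be counted by
$N_0$, with denominators $h$ and $h'$, and suppose that $W=Z'-Z$ has rank $r$ with
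$1\le r<e$. By symmetry we may assume that $\ve'\le\ve$. Put
$$
C=\ker W,\quad C'=\ker W^{\mathsf T},\quad X=\|b_\ve bC\|,\quad
X'=\|(a_\ve a)^{-\mathsf T}C'\|,\quad G=\gcd(h,h').
$$
The matrices $Z$ and $Z'$ agree on $C$, and their transposes agree on $C'$. So
$\den(Z|_C)$ and $\den(Z^{\mathsf T}|_{C'})$ both divide $G$. As $Z$ is not bad,
$$
X,X'\ge X_0:=(\eta h^s)^{1/e}G^{-2}.
$$
The exterior power $\bigwedge^rW$ is a rational multiple of the tensor product of the
primitive Pl\"ucker vectors of $C'^\perp$ and $C^\perp$. A minor of $W$ is a signed sum
of products of a minor of $Z$ and a minor of $Z'$, so it lies in $(hh')^{-1}\Z$. The
multiplier is therefore at least $1/(hh')$ in absolute value. A primitive sublattice of
a unimodular lattice has the same covolume as its annihilator in the dual lattice.
Hence
$$
\frac{XX'}{hh'}\le\Big\|\bigwedge\nolimits^r\big(a_\ve aWb^{-1}b_\ve^{-1}\big)\Big\|\ll\rho_\ve^r,
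$$
where the last step holds because $taWb^{-1}$ is a difference of two points of
$V(\ve)$. We conclude that
\begin{equation}\label{range}
X_0\le\|b_\ve bC\|\ll X_0\cdot\eta^{-2/e}\,h^{1-2s/e}\,h'\,G^4\rho_\ve^r.
\end{equation}

Condition (\ref{range}) involves only $h$, $h'$, $b$ and $C$. We keep it, forget that
$Z$ and $Z'$ are cyclic and not bad, and apply Lemma~\ref{l3}(ii). By Lemma~\ref{l1},
the number of pairs of classes of denominators $h,h'$ that agree on $C$ is
\begin{align*}
\sum_{g\mid G}J_s(g)\,g^{2r}J_r(h/g)J_r(h'/g)
&\ll(hh')^{n-1-s}\omega(h)\omega(h')\sum_{g\mid G}g^{1-r}\\
&\ll(hh')^{n-1-s}\omega(h)\omega(h')\,G^\kappa.
\end{align*}
Next we sum over $C$ and average over $b$, using Lemma~\ref{l3}(i). The weight
$\|bC\|^{-e}$ turns the radial measure into $dX/X$. The ratio $\|b_\ve bC\|/\|bC\|$
depends only on $\ve$ and $u=bC$. So for each $u$ the radial integral is the logarithm
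of the ratio of the endpoints in (\ref{range}), or zero if the range is empty. In
either case it is $O_\eta\big((h^{1-2s/e}h'G^4\rho_\ve^r)^\kappa\big)$. The pairs in
question thus contribute
$$
\ll_\eta\sum_{\substack{h,h'\in S\\ \ve'\le\ve}}h^{n-1-\alpha}h'^{\,n-1-\alpha'}\omega(h)\omega(h')\,G^{5\kappa}\,\rho_\ve^{\kappa r}\,\Gamma_s(\ve,\ve')
$$
to $\E N_0^2$, where $\alpha=s-\kappa(1-2s/e)$ and $\alpha'=s-\kappa$. Now
$$
1-\frac{\alpha+\alpha'}n=\frac re+\frac{\kappa r}{e^2}.
$$
By (\ref{sect}) the sum is therefore $O(\mathfrak S(\alpha,\alpha',5\kappa))$. Since
$\kappa\le1/(10n)$, the bound (\ref{frakS}) applies.

\bigskip
\noindent\textbf{Conclusion.} The pairs with $Z=Z'$ contribute $O(\mu)$. Collecting
the estimates and using (\ref{bad2}), we have
$$
\E N_0\ge(1-O(\eta))\mu,\qquad\E N_0^2\le\mu^2+O_\eta(\mu^{2-1/n}).
$$
By the Cauchy--Schwarz inequality, $N>0$ with probability at least
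$1-O(\eta)-O_\eta(\mu^{-1/n})$. Given $h_0$, the divergence of the series allows us to
choose $S\subset[h_0,\infty)$ with $\mu$ arbitrarily large. Let $\mu\to\infty$ and then
$\eta\to0$. We find that almost surely there is a matrix $Z$ with $\den Z\ge h_0$ and
$tqZ\in V(\psi(\den Z))$. This holds for every $h_0$, which proves (\ref{goal}) and
completes the proof of Theorem~\ref{t1}.
\eop

\section{Further results and questions}

\noindent\textbf{Hausdorff measures.} Recall that $D=d(n-d)$ is the dimension of
$\Gr(d,n)$. Theorem~\ref{t1} yields a theorem of Jarn\'{\i}k type, again without
monotonicity.

\begin{theorem}\label{t3}
Let $n\ge3$, $D-c<\sigma<D$ and $\psi:\N\to[0,1]$. The $\sigma$-dimensional Hausdorff
measure of $\cA(\psi)$ is zero or infinite according as
$\sum_h\Phi(h)\psi(h)^{\sigma-D+c}$ converges or diverges. In particular, for
$\tau\ge n/c$,
$$
\dim\cA(h\mapsto h^{-\tau})=D-c+\frac n\tau.
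$$
\end{theorem}

\pf The convergence case follows from (\ref{cover}). For divergence we use the mass
transference principle of Allen and Baker \cite[Theorem~1]{AB} in the following form.
Let $\Sigma_k\subset\Gr(d,n)$, and write $\Sigma_k(\ve)$ for the $\ve$-neighbourhood of
$\Sigma_k$. Suppose that, uniformly for small $\ve<\rho$, each ball of radius $\rho$
centred on $\Sigma_k$ meets $\Sigma_k(\ve)$ in measure $\asymp\ve^c\rho^{D-c}$. If
$\ve_k\to0$ and $\limsup\Sigma_k(\ve_k^{(\sigma-D+c)/c})$ has full measure, then
$\limsup\Sigma_k(\ve_k)$ has infinite $\sigma$-dimensional measure.

We may decrease $\psi$ so that all terms of the series are at most $1$. The series still
diverges, and now $\psi(h)\to0$. In view of Theorem~\ref{t1}, it remains to check the
scaling condition for the sets $\Sigma_B$, which are all congruent. Near a point $A$
with $\dim A\cap B=j+k$, take a graph chart adapted to $B$ as in Lemma~\ref{l6}. In it,
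$\Sigma_B$ is the set where a block $Y$ of size $(j'+k)\times(j+k)$ has rank at most
$k$. Finitely many such charts suffice, and the case $k=0$ is clear.

Let $Y$ have rank $k\ge1$ and let $Y_{11}$ be a $k\times k$ submatrix of largest absolute
determinant. Then $Y_{22}=Y_{21}Y_{11}^{-1}Y_{12}$, and the matrices
$P=Y_{21}Y_{11}^{-1}$ and $Q=Y_{11}^{-1}Y_{12}$ are bounded by Cramer's rule. For two
such matrices with the same position of $Y_{11}$,
$$
Y_{22}-Y'_{22}=P(Y_{12}-Y'_{12})+(Y_{21}-Y'_{21})Q'-P(Y_{11}-Y'_{11})Q'.
$$
So $\Sigma_B$ lies in finitely many Lipschitz graphs of codimension $c$, which gives the
upper bound. For the lower bound, within distance $\rho/2$ of any point of $\Sigma_B$
there is another at which $Y$ has $k$ singular values $\gg\rho$. Near that point
$\Sigma_B$ contains a Lipschitz graph over a ball of radius $\asymp\rho$.
\eop

\medskip
\noindent\textbf{Several angles at once.} Let $\boldsymbol\theta(A,B)$ be the
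non-decreasing vector of the angles $\theta_i(A,B)$ with
$\max(0,d+e-n)<i\le\min(d,e)$. Call a Borel set $\Omega$ of such vectors \emph{solid} if,
along with any vector, it contains all those that are coordinatewise no larger. Let
$v(\Omega)=|\{A:\boldsymbol\theta(A,B)\in\Omega\}|$, which does not depend on $B$. The next
statement allows a different error function for each angle, or a condition on the
product of the angles.

\begin{theorem}\label{t4}
Let $n\ge3$ and $2e\ne n$, and let $\Omega_1,\Omega_2,\dots$ be solid. The set of $A$ such
that $\boldsymbol\theta(A,B)\in\Omega_{H(B)}$ for infinitely many rational $B\in\Gr(e,n)$
has measure $0$ or $1$ according as $\sum_h\Phi(h)v(\Omega_h)$ converges or diverges.
\end{theorem}

\pf The convergence case is the Borel--Cantelli lemma. For divergence, take $A_0$ and
$x_0$ from Lemma~\ref{l6} with $j=\min(d,e)$, and let $V$ be a small neighbourhood of $x_0$.
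The stabiliser of $A_0$ in $\mathrm O(n)$ acts transitively on the compact set
$\{B:\boldsymbol\theta(A_0,B)=0\}$. So finitely many translates of $\{B_x:x\in V\}$ under this
stabiliser cover a neighbourhood of that set. For small fixed $\delta>0$, the sets
$$
T_h=\{x\in V:\boldsymbol\theta(A_0,B_x)\in\delta\Omega_h\}
$$
therefore satisfy $|T_h|\gg v(\delta\Omega_h)$. By \cite{Ja}, the density of $v$ is
proportional to
$$
\prod_i(\sin\theta_i)^{|n-d-e|}(\cos\theta_i)^{|d-e|}\prod_{i<k}\sin(\theta_k-\theta_i)\sin(\theta_k+\theta_i),
$$
whence $v(\delta\Omega_h)\gg v(\Omega_h)$. If $tq$ is near the identity and
$tqZ\in T_{\den Z}$, then $H(B_Z)=\den Z$. By (\ref{angle}) and solidity we also have
$\boldsymbol\theta((tq)^{-1}A_0,B_Z)\in\Omega_{\den Z}$. We conclude from Theorem~\ref{t2} as
in \S3.
\eop

For $e=m$ our argument used the shape of the targets, through Lemma~\ref{l7}.

\begin{question}
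Let $e=m\ge2$ and let $T_h\subset M$ be Borel sets with $\sum\Phi(h)|T_h|=\infty$. For almost
every $tq\in\cQ$, are there infinitely many $Z$ with $tqZ\in T_{\den Z}$?
\end{question}

\noindent A positive answer would remove the condition $2e\ne n$ from Theorem~\ref{t4}.

\bigskip
\noindent\textbf{Other heights.} For non-monotonic $\psi$ the set $\cA(\psi)$ depends on the
norm used to define the height. Our proof relies on (\ref{height}), and so on the supremum
norm.

\begin{question}
What is the analogue of Theorem~\ref{t1} for the Euclidean height and arbitrary $\psi$?
\end{question}

\medskip
\noindent\textbf{Algebraic numbers.} Questions 6 and 7 of \cite{BV1} ask for zero-one laws for
small values of integer polynomials and for approximation by algebraic numbers. They concern the
case $d=1$, $e=n-1$ with $A$ confined to the Veronese curve. Our method needs the open orbit in
Lemma~\ref{l6} and does not answer them.

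{\small
\begin{thebibliography}{99}

\bibitem{AB} D. Allen and S. Baker, \emph{A general mass transference principle}, Selecta Math.
25 (2019), article 39.

\bibitem{BV1} V. Beresnevich and S. Velani, \emph{A note on zero-one laws in metrical Diophantine
approximation}, Acta Arith. 133 (2008), 363--374.

\bibitem{BV2} V. Beresnevich and S. Velani, \emph{Classical metric Diophantine approximation
revisited: the Khintchine--Groshev theorem}, Int. Math. Res. Not. (2010), 69--86.

\bibitem{Ch} M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. 33
(1984), 891--910.

\bibitem{FT} H. Furstenberg and I. Tzkoni, \emph{Spherical functions and integral geometry},
Israel J. Math. 10 (1971), 327--338.

\bibitem{Ga1} P. X. Gallagher, \emph{Approximation by reduced fractions}, J. Math. Soc. Japan 13
(1961), 342--345.

\bibitem{Ga2} P. X. Gallagher, \emph{Metric simultaneous diophantine approximation II},
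Mathematika 12 (1965), 123--127.

\bibitem{Gu} G. Guillot, \emph{Independence of the Diophantine exponents associated with linear
subspaces}, arXiv:2406.07082.

\bibitem{Ja} A. T. James, \emph{Normal multivariate analysis and the orthogonal group}, Ann. Math.
Statist. 25 (1954), 40--75.

\bibitem{Jo} E. Joseph, \emph{On the approximation exponents for subspaces of $\R^n$},
arXiv:2106.04313.

\bibitem{Ki} S. Kim, \emph{Mean value formulas on sublattices and flags of the random lattice},
arXiv:2005.10874.

\bibitem{KM} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of
Math. 192 (2020), 251--307.

\bibitem{La} M. Laurent, \emph{On transfer inequalities in Diophantine approximation}, in Analytic
Number Theory, Cambridge Univ. Press, 2009, 306--314.

\bibitem{Mo} N. Moshchevitin, \emph{\"Uber die Winkel zwischen Unterr\"aumen}, arXiv:1902.03546.

\bibitem{PY} R. Pfitscher and S. Yu, \emph{A Schmidt counting theorem for Grassmannians},
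arXiv:2611.35829.

\bibitem{PV} A. D. Pollington and R. C. Vaughan, \emph{The $k$-dimensional Duffin and Schaeffer
conjecture}, Mathematika 37 (1990), 190--200.

\bibitem{Ra} F. A. Ram\'{\i}rez, \emph{The Duffin--Schaeffer conjecture for systems of linear
forms}, J. London Math. Soc. 109 (2024).

\bibitem{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955),
249--287.

\bibitem{Ru} B. Rubin, \emph{Norm estimates for $k$-plane transforms and geometric inequalities},
arXiv:1801.00186.

\bibitem{Sa} N. de Saxc\'e, \emph{Rational approximations to linear subspaces}, Ann. of Math. 203
(2026), no.~3.

\bibitem{Sc1} W. M. Schmidt, \emph{A metrical theorem in geometry of numbers}, Trans. Amer. Math.
Soc. 95 (1960), 516--529.

\bibitem{Sc2} W. M. Schmidt, \emph{On heights of algebraic subspaces and diophantine
approximations}, Ann. of Math. 85 (1967), 430--472.

\bibitem{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46
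(1945), 340--347.

\bibitem{Th} J. L. Thunder, \emph{Higher-dimensional analogs of Hermite's constant}, Michigan Math.
J. 45 (1998), 301--314.

\end{thebibliography}
}

\end{document}
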